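\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\def\proof{\noindent{\bf Proof:}\hskip10pt}
\def\QED{\hfill $\Box$}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\H{\mathbb{H}}
\def\e{{\rm e}}
\def\ee{{\bf e}}
\def\d{{\rm d}}
\def\J{{\cal J}}
\def\G{{\cal G}}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}
\centerline{\LARGE \bf Langevin Processes at an Absorbing}
\vskip 2mm
\centerline{\LARGE \bf Boundary and Conformal Welding}
\vskip 15mm

\noindent{\bf Summary. }{\small We consider a particle whose velocity is an arbitrary L\'evy process, in the presence of an absorbing obstacle. We show that the part played by the Wiener-Hopf factorization for the L\'evy process is played, for its integral, by a conformal welding. The welding map gives the joint law of the hitting time and the impact velocity. It also enables us to prove that, for every L\'evy noise, the reflecting motion is unique in law, and to compute its distribution. We deduce closed formulas in the spectrally negative case and scaling exponents in the stable case. The same method determines the law of the time that integrated Brownian motion spends above $0$.}
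\vskip 5mm
\noindent
{\bf A.M.S. Classification.} {\tt Primary 60 G 51, 60 J 50. Secondary 30 C 62, 60 G 52}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Let $B=(B_t,t\geq 0)$ be a real L\'evy process with characteristic exponent $\Psi$, so that $\E(\e^{ikB_t})=\e^{-t\Psi(k)}$. A particle started from $x$ with velocity $v$, and submitted to the force $\dot B$, performs the free Langevin motion
$$Y_t=x+\int_0^t\dot Y_s\,\d s\,,\qquad \dot Y_t=v+B_t\,.$$
We write $\P_{x,v}$ for its law. Suppose that an obstacle stands at $0$ and absorbs the velocity of the particle at each impact. Two questions arise. What is the joint law of the time
$$\zeta=\inf\{t>0: Y_t=0\}$$
of the first impact and of the velocity $\dot Y_\zeta$? And do the equations of motion determine what happens afterwards?

When $B$ is a Wiener process, the first question was answered by McKean \cite{McK}, Goldman \cite{Gol}, Gor'kov \cite{Gor} and Lachal \cite{La}. The second was raised by Maury and answered by Bertoin \cite{Be07,Be08}, who constructed a reflecting process and proved its uniqueness in law. See Jacob \cite{Ja10,Ja11}, B\'ethencourt \cite{Bet} and Jabir and Profeta \cite{JP} for further developments.

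The construction in \cite{Be07} samples $Y$ at the zeros of its velocity, between which $Y$ is monotone. Much of the literature on the first question rests on the same device (see \cite{Si,Vy,BBT}), which breaks down when the velocity can jump across $0$ in both directions. For stable noises, after earlier work of Simon \cite{Sim}, Profeta and Simon \cite{PS} used self-similarity to find the law of $\dot Y_\zeta$ and the tail exponent of $\zeta$. Asymptotic results are also available under moment conditions \cite{AD,DDG,DW}; see \cite{AS} for a survey. For $B$ itself, the Wiener-Hopf factorization solves the first passage problem in complete generality. As far as we know, no such tool has been available for its integral.

The aim of this work is to provide one. Fix $q>0$ and draw in the complex plane the curve
$$Q(ik)=i\int_0^k(q+\Psi(y))\,\d y\,,\qquad k\in\R\,.$$
Glue the right half-plane to the domain on the left of this curve, by identifying $ik$ with $Q(ik)$. We shall see that the resulting surface is always conformally equivalent to $\C$. If $\Phi$ denotes the uniformizing map, then for $a,b>0$
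\begin{equation}\label{intro1}
\int_0^\infty v\e^{-av}\,\E_{0,v}\big(\e^{-q\zeta+b\dot Y_\zeta}\big)\,\d v=\frac1{(a-b)^2}-\frac{\Phi'(a)\Phi'(b)}{(\Phi(a)-\Phi(b))^2}\,.
\end{equation}
The right-hand side is, up to its sign, the Grunsky kernel of $\Phi$. A companion formula covers starting points away from the obstacle (Theorem \ref{T1}).

The rigidity of this conformal structure settles the second question as well. For every L\'evy process, the reflecting motion exists and is unique in law (Theorem \ref{T2}). If it starts at rest, and if $V$ denotes its velocity, $A$ the total impulse given by the obstacle and $\ee$ an independent exponential time with parameter $q$, then
\begin{equation}\label{intro2}
\frac q{q+\Psi(k)}=\E\big(\e^{-ikA_\ee}\big)\,\E\big(\e^{ikV_\ee}\big)\,,\qquad \E\big(\e^{-aA_\ee}\big)=\frac{\Phi'(0)}{\Phi'(a)}\,.
\end{equation}
No assumption on moments, symmetry, regularity or jumps is needed.

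We shall first construct $\Phi$ and prove a Liouville theorem on the welded surface. The link with probability is a Fourier-Hankel transform, which turns the generator of $(Y,\dot Y)$ into the Cauchy-Riemann operator of that surface. We then treat the two questions in turn. Our formulas are as explicit as $\Phi$ is: we compute it when $B$ has no positive jumps, and find its growth when $B$ is stable. Finally, we determine the analog of L\'evy's arcsine law for integrated Brownian motion, of which, to our knowledge, only the first few moments had been computed \cite{Bou,Bur}.

Conformal gluing has long been used, in a different way, for random walks in a quadrant \cite{FIM}. The length-area argument of Section 2 is a classical method \cite{Ah}, and (\ref{intro2}) should be compared with the pathwise form of the Wiener-Hopf factorization due to Greenwood and Pitman \cite{GP}. We know of no earlier connection between welding and integrated processes.

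\section{Construction of the welding map}

The number $q>0$ is fixed, and $c$ stands for a positive finite constant whose value may change from one occurrence to the next. We write $z=\xi+ik$, and $\H_+$, $\H_-$ for the open half-planes $\{\xi>0\}$, $\{\xi<0\}$. Recall that $\Psi$ is continuous, $\Re\Psi\geq0$, $\Psi(-k)=\overline{\Psi(k)}$ and $|\Psi(k)|\leq c(1+k^2)$. Set
$$Q(z)=\xi+i\int_0^k(q+\Psi(y))\,\d y\,,\qquad \xi\leq 0\,.$$
The imaginary part of $Q$ is an increasing function of $k$, with $|\Im Q|\geq q|k|$. Hence $Q$ is a ${\cal C}^1$-diffeomorphism from $\overline\H_-$ onto the closure of the domain $\Omega$ on the left of the curve $Q(i\R)$. It commutes with conjugation and fixes the negative axis.

Let us call a function $f$ {\it $\Psi$-analytic} if it is continuous, has locally square integrable first derivatives, and solves almost everywhere
\begin{equation}\label{CR}
\frac{\partial f}{\partial k}=im\,\frac{\partial f}{\partial \xi}\,,\qquad\hbox{where}\quad m=1\hbox{ on }\H_+\,,\quad m=q+\Psi(k)\hbox{ on }\H_-\,.
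\end{equation}
Then $f$ is holomorphic on $\H_+$, and $f\circ Q^{-1}$ is holomorphic on $\Omega$. Off the imaginary axis, we write $f'=\partial f/\partial\xi$.

Equation (\ref{CR}) is a Beltrami equation, whose coefficient $(1-m)/(1+m)$ has modulus bounded away from $1$ on compact sets. The measurable Riemann mapping theorem and the uniformization theorem thus provide a $\Psi$-analytic homeomorphism from $\C$ onto either $\C$ or a disc. By Sto\"\i low's theorem, the $\Psi$-analytic functions are exactly the holomorphic functions of this homeomorphism; see Chapter 5 in \cite{AIM}. The following property of characteristic exponents will rule out the disc.

\begin{lemma}\label{L1}
For every $k>0$, we have $k|q+\Psi(k)|\leq c|Q(ik)|$.
\end{lemma}

\proof Set $\Psi_1(k)=k^{-1}\int_0^k\Psi(y)\d y$, so that $|Q(ik)|=k|q+\Psi_1(k)|$. Write $s^2$ for the Gaussian coefficient and $\Pi$ for the L\'evy measure. In the L\'evy-Khintchine formula for $\Psi-2\Psi_1$, the linear terms cancel, and we get
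$$\Psi(k)-2\Psi_1(k)=\frac{s^2k^2}6+\int h(kx)\Pi(\d x)\,,\qquad h(u)=2\,\frac{\e^{iu}-1}{iu}-1-\e^{iu}\,.$$
On the other hand,
$$\Re\Psi_1(k)=\frac{s^2k^2}6+\int\Big(1-\frac{\sin kx}{kx}\Big)\Pi(\d x)\,.$$
Since $h$ is bounded and is $O(u^2)$ at $0$, we have $|h(u)|\leq c(1-\sin u/u)$. Thus $|\Psi-2\Psi_1|\leq c\,\Re\Psi_1$. As both $q$ and $\Re\Psi_1$ are at most $|q+\Psi_1|$, the claim follows. \QED

\begin{proposition}\label{P1}
{\rm (i)} There is a unique $\Psi$-analytic homeomorphism $\Phi$ from $\C$ onto $\C$ with $\Phi(0)=0$ and $\Phi(1)=1$. It is real and increasing on $\R$.

\noindent{\rm (ii)} Every $\Psi$-analytic function on $\C$ with at most polynomial growth is a polynomial in $\Phi$.
\end{proposition}

\proof Take a $\Psi$-analytic homeomorphism $\Phi$ onto $\C$ or a disc, normalized by an affine map so that $\Phi(0)=0$ and $\Phi(1)=1$. We shall show that for some $\delta>0$,
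\begin{equation}\label{growth}
|\Phi(z)|\geq|z|^\delta\qquad\hbox{whenever $|z|$ is large enough.}
\end{equation}

For $r>0$, let $\alpha_r$ be the component of $\Omega\cap\{|w|=r\}$ which contains $-r$. It is a symmetric arc, with extremities $Q(\pm ik_r)$ for some $k_r>0$. The union of $Q^{-1}(\alpha_r)$ and of the half-circle $\{b\in\over\H_+: |b|=k_r\}$ is a Jordan curve $\gamma_r$, which meets the real axis only at $-r$ and $k_r$. As $|Q(ik_r)|=r$, these curves are disjoint. They are therefore nested, and $k_r$ increases with $r$. Fix $r_0\geq1$ such that $k_{r_0}>1$. The bounds $|\Im Q|\geq q|k|$ and $|Q(ik)|\leq c(1+|k|^3)$ show that $\gamma_r$ lies in the disc of radius $cr^3$ when $r\geq r_0$. Hence, if $|z|$ is large and $R=|z|^{1/4}$, then for $r_0\leq r\leq R$ the curve $\Phi(\gamma_r)$ surrounds $0$ and $1$ but not $\Phi(z)$.

Set $\Lambda=1+|\Phi(z)|$. Consider the metric $|\d\omega|/|\omega|$ on the annulus $\{1/3<|\omega|<3\Lambda\}$, extended by $0$ outside; its area is $S=2\pi\ln(9\Lambda)$. Each of the curves $\Phi(\gamma_r)$ contains a point of modulus at least $1$ and a point of modulus at most $\Lambda$. Either it stays in the annulus and winds around $0$, or it crosses one of the rings $\{1/3<|\omega|<1\}$ and $\{\Lambda<|\omega|<3\Lambda\}$. In both cases its length is at least $1$.

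Write $L_+(k)$ for the length of the image by $\Phi$ of the half-circle of radius $k$ in $\H_+$, and $L_-(r)$ for that of $\Phi\circ Q^{-1}(\alpha_r)$. Since $\Phi$ is conformal on $\H_+$ and $\Phi\circ Q^{-1}$ is conformal on $\Omega$, the Cauchy-Schwarz inequality gives
$$\int_0^\infty L_+(k)^2\frac{\d k}k\leq\pi S\,,\qquad \int_0^\infty L_-(r)^2\frac{\d r}r\leq 2\pi S\,.$$
By Lemma \ref{L1}, the function $s\mapsto\ln|Q(i\e^s)|$ is Lipschitz, and it maps $\ln k_r$ to $\ln r$. So the image of the measure $\d r/r$ by $r\mapsto k_r$ is at most $c\,\d k/k$, and
$$\ln(R/r_0)\leq\int_{r_0}^R\big(L_+(k_r)+L_-(r)\big)^2\frac{\d r}r\leq c\ln(9\Lambda)\,.$$
This proves (\ref{growth}).

In particular $\Phi$ is unbounded, hence onto $\C$. It is unique because the automorphisms of $\C$ are affine. As $z\mapsto\overline{\Phi(\bar z)}$ fulfills the same requirements, $\Phi$ is real on $\R$, and (i) follows. Last, a function $f$ as in (ii) has the form $P\circ\Phi$ with $P$ entire, and $P$ has polynomial growth by (\ref{growth}). \QED

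\vskip 2mm
We call $\Phi$ the {\it welding map}. To relate it to the Langevin process, introduce
$$\J(y)=\sum_{n\geq0}\frac{y^n}{(n!)^2}=J_0(2\sqrt{-y})\,,\qquad y\leq0\,,$$
where $J_0$ is the Bessel function. Then $|\J|\leq1$, and one reads on the series that
\begin{equation}\label{bessel}
\frac{\partial}{\partial x}\J(\xi x)=\int_0^\xi\J(sx)\,\d s\,.
\end{equation}
The Fourier-Hankel transform of a finite measure $M$ on $\R_+\times\R$ is
$$\widetilde M(z)=\int \e^{ikv}\J(\xi x)\,M(\d x,\d v)\,,\qquad z\in\overline\H_-\,.$$
It determines $M$, because $\int_{-\infty}^0\e^{\lambda\xi}\J(\xi x)\d\xi=\lambda^{-1}\e^{-x/\lambda}$ for $\lambda>0$. By a {\it test function} we mean a function of the form
$$u(x,v)=\J(\xi x)\,\hat\varphi(v)\,,\qquad\hbox{where}\quad\hat\varphi(v)=\int\e^{ikv}\varphi(k)\,\d k\,,$$
with $\xi\leq0$ and $\varphi$ smooth and compactly supported. Let $\G$ be the generator of $(Y,\dot Y)$, that is the sum of $v\,\partial/\partial x$ and of the generator of $B$ acting on $v$. By (\ref{bessel}) and an integration by parts,
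\begin{equation}\label{gen}
(q-\G)u(x,v)=\int\e^{ikv}\Big((q+\Psi(k))\varphi(k)\J(\xi x)-i\varphi'(k)\int_0^\xi\J(sx)\d s\Big)\d k\,,
\end{equation}
which is a bounded function.

\begin{lemma}\label{Lemma2}
Let $M$ be a finite measure on $\R_+\times\R$ and $G$ a continuous function on $i\R$. Suppose that for every test function $u$,
\begin{equation}\label{balance}
\int(q-\G)u\,\d M=\int G(ik)\varphi(k)\,\d k\,.
\end{equation}
Then the function
$$f(z)=\int_0^{ik}G(b)\,\d b+\int_0^\xi\widetilde M(s+ik)\,\d s$$
is of class ${\cal C}^1$ on $\overline\H_-$, where it solves (\ref{CR}), and $f'=\widetilde M$.
\end{lemma}

\proof Denote the second integral by $F(z)$. By (\ref{gen}), the hypothesis states that for each $\xi\leq 0$,
$$(q+\Psi(k))\widetilde M(z)+i\frac{\partial F}{\partial k}(z)=G(ik)$$
in the sense of distributions in $k$. Thus $\partial F/\partial k$ is continuous, and
$\partial f/\partial k=iG(ik)+\partial F/\partial k=i(q+\Psi(k))\widetilde M(z)$. \QED

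\vskip 2mm
We shall use this lemma as follows. Suppose that $G$ extends to a function which is continuous on $\overline\H_+$ and holomorphic on $\H_+$, and set $f(b)=\int_0^bG$ there. Then $f$ is locally Lipschitz on $\C$, and hence $\Psi$-analytic. It has polynomial growth as soon as $G$ has, because $\widetilde M$ is bounded.

\section{The first impact}

In this section, the particle starts either from $x>0$, or from $0$ with a positive velocity. Then $\zeta>0$ is predictable, so $B$ does not jump at time $\zeta$ and $\dot Y_\zeta\leq0$ a.s. on $\{\zeta<\infty\}$. Expressions containing the factor $\e^{-q\zeta}$ are taken to be $0$ when $\zeta=\infty$.

For $a>0$, we consider the finite measures
\begin{eqnarray*}
M_a(\cdot)&=&\int_0^\infty v\e^{-av}\,\E_{0,v}\Big(\int_0^\zeta\e^{-qt}{\bf 1}_{\{(Y_t,\dot Y_t)\in\cdot\}}\d t\Big)\d v\,,\\
\nu_a(\cdot)&=&\int_0^\infty v\e^{-av}\,\E_{0,v}\big(\e^{-q\zeta},\dot Y_\zeta\in\cdot\big)\,\d v\,.
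\end{eqnarray*}
We begin with a version of the classical duality by time reversal.

\begin{lemma}\label{L3}
The measure $M_a$ has the density $\E_{x,-v}(\e^{-q\zeta+a\dot Y_\zeta})$ with respect to $\d x\,\d v$ on $]0,\infty[\times\R$. Moreover $\nu_a(\d v)\leq|v|\,\d v$.
\end{lemma}

\proof Set $y_t=vt+\int_0^tB_s\d s$, and call $t>0$ a record if $y_s>y_t$ for all $s<t$. The map $t\mapsto-y_t$ is a bijection from the set of records onto the set of positions $x>0$ from which the obstacle is reached, and its inverse gives the hitting time. At almost every record, its derivative is $(v+B_t)^-$. By the change of variables formula for locally Lipschitz maps, we have for every measurable $g\geq0$
\begin{eqnarray*}
&&\int_0^\infty\d x\int\d v\,g(x,-v)\,\E_{x,v}\big(\e^{-q\zeta+a\dot Y_\zeta}\big)\\
&=&\int_0^\infty\d t\,\e^{-qt}\,\E\Big(\int\d v\,(v+B_t)^-\e^{a(v+B_t)}g(-y_t,-v){\bf 1}_{\{t\ {\rm is\ a\ record}\}}\Big).
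\end{eqnarray*}
Substitute $w=-v-B_t$ in the inner integral. Then
$$y_{t-s}-y_t=ws+\int_0^s(B_t-B_{(t-r)-})\,\d r\,,\qquad 0\leq s\leq t\,,$$
has the law of $Y$ under $\P_{0,w}$. Its terminal position is $-y_t$ and its terminal velocity is $w+B_t=-v$. It stays positive on $]0,t]$ if and only if $t$ is a record. The right-hand side above thus equals $\int g\,\d M_a$, which is our first claim.

Next, let $I$ be a bounded open interval and $s=\sup_{v\in I}|v|$. On the event $\{\zeta<\infty,\dot Y_\zeta\in I\}$, and for all small enough $\varepsilon>0$, the pair $(Y,\dot Y)$ lies in $]0,\varepsilon]\times I$ throughout the time interval $]\zeta-\varepsilon/s,\zeta[$. As the density of $M_a$ is at most $1$, Fatou's lemma yields
$$s^{-1}\nu_a(I)\leq\liminf_{\varepsilon\to0+}\varepsilon^{-1}M_a(]0,\varepsilon]\times I)\leq|I|\,.$$
Since $I$ is arbitrary, the second claim follows. \QED

\begin{theorem}\label{T1}
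Let $B$ be any L\'evy process, and $q,a>0$.

\noindent{\rm (i)} Formula (\ref{intro1}) holds for every $b\in\H_+\setminus\{a\}$.

\noindent{\rm (ii)} For every $z=\xi+ik\in\H_-$,
$$\int_0^\infty\d x\int_\R\d v\;\e^{-ikv}\J(\xi x)\,\E_{x,v}\big(\e^{-q\zeta+a\dot Y_\zeta}\big)=\frac{\Phi'(a)\Phi'(z)}{(\Phi(a)-\Phi(z))^2}\,.$$
\end{theorem}

\proof For a test function $u$, Dynkin's formula reads
$$\E_{0,v}\Big(\int_0^\zeta\e^{-qt}(q-\G)u(Y_t,\dot Y_t)\,\d t\Big)=\hat\varphi(v)-\E_{0,v}\big(\e^{-q\zeta}\hat\varphi(\dot Y_\zeta)\big)\,.$$
Integrating against $v\e^{-av}\d v$, we see that $M_a$ fulfills (\ref{balance}) with
$$G(b)=\frac1{(a-b)^2}-\int\e^{bv}\nu_a(\d v)\,.$$
As $\nu_a$ is carried by $]-\infty,0]$, the last integral is bounded and continuous on $\overline\H_+$ and holomorphic on $\H_+$. The pole of $G$ at $a$ has no residue, so the primitive of $G$ is single-valued. Lemma \ref{Lemma2} thus provides a $\Psi$-analytic function $f$ on $\C\setminus\{a\}$, which is $O(|z|)$ at infinity, and such that $f'=\widetilde M_a$ on $\H_-$ and $f'=G$ on $\H_+$.

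Near $a$, we have $f(b)=(a-b)^{-1}+O(1)$. The singularity of
$$f(z)-\frac{\Phi'(a)}{\Phi(a)-\Phi(z)}$$
is therefore removable, and by Proposition \ref{P1} this difference is a polynomial in $\Phi$. Lemma \ref{L3} shows that $\int\e^{bv}\nu_a(\d v)\leq b^{-2}$ for $b>0$, so $f(b)$ remains bounded as $b\to+\infty$, whereas $\Phi(b)\to\infty$. The polynomial is thus constant. Differentiating on $\H_+$ gives (i). Differentiating on $\H_-$ and applying Lemma \ref{L3} gives (ii). \QED

\vskip 2mm
Since Laplace and Fourier-Hankel transforms are injective, Theorem \ref{T1} specifies the law of $(\zeta,\dot Y_\zeta)$ under $\P_{0,v}$ for almost every $v>0$, and under $\P_{x,v}$ for almost every $(x,v)$. For the survival probability, the answer takes a simpler form.

\begin{corollary}\label{C1}
The function $\Phi$ is convex on $\R_+$, its right-derivative $\Phi'(0)$ at $0$ is positive, and
$$\int_0^\infty\e^{-av}\,\E_{0,v}\big(1-\e^{-q\zeta}\big)\,\d v=\frac{\Phi'(0)}{\Phi(a)}\,,\qquad a>0\,.$$
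\end{corollary}

\proof Let $0<b<a$, and write $(a-b)^{-2}=\int_0^\infty v\e^{-av}\e^{bv}\d v$ in (\ref{intro1}). Integrating in the first variable from $a$ to $\infty$, we get
$$\frac{\Phi'(b)}{\Phi(a)-\Phi(b)}=\int_0^\infty\e^{-av}\Big(\e^{bv}-\E_{0,v}\big(\e^{-q\zeta+b\dot Y_\zeta}\big)\Big)\d v\,.$$
The right-hand side is non-decreasing in $b$. Multiplying by $\Phi(a)$ and letting $a\to\infty$, we see that so is $\Phi'(b)$. The other assertions follow by letting $b\to0+$. \QED

\section{Existence and uniqueness of the reflecting process}

We now let the particle go on after its impacts. Fix an initial state $(x,v)$ with either $x>0$, or $x=0$ and $v\geq0$. A {\it reflecting solution} is a c\`adl\`ag adapted triple $(X,V,A)$, defined on some filtered space which satisfies the usual conditions and on which $B$ is an $({\cal F}_t)$-L\'evy process, with the following two properties. First, the equations of motion hold:
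\begin{equation}\label{R1}
X_t=x+\int_0^tV_s\,\d s\geq0\,,\qquad V_t=v+B_t+A_t\,.
\end{equation}
Second, the obstacle only pushes, and only so as to leave the particle at rest:
\begin{equation}\label{R2}
A\hbox{ is non-decreasing},\quad A_0=0\,,\quad\d A\hbox{ is carried by }\{t: X_t=V_t=0\}\,.
\end{equation}
Note that (\ref{R1}) forces $V_t\geq0$ when $X_t=0$. We do not assume the Markov property, nor that $A$ is purely discontinuous, nor that the particle spends zero time at $0$. When $B$ is a Wiener process, the process of \cite{Be07,Be08} is a reflecting solution.

Existence follows from the most natural numerical scheme, in which the particle receives the increment of $B$ at each step of a time grid.

\begin{lemma}\label{L4}
There exists a reflecting solution for every initial state.
\end{lemma}

\proof Replace $B$ by $B^n_t=B_{\lfloor nt\rfloor/n}$. Then (\ref{R1}) and (\ref{R2}) have an explicit non-anticipating solution $(X^n,V^n,A^n)$. The particle moves at constant velocity between grid times, stops if it meets the obstacle, and its velocity is replaced by its positive part whenever it lies at $0$. The process $A^n$ is a step function. Considering its last jump before time $t$, we see that
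\begin{equation}\label{closed}
A^n_s<A^n_t\quad\Longrightarrow\quad\min_{[s,t]}X^n=0\quad\hbox{and}\quad A^n_t\leq\sup_{[s,t]}(-v-B^n)\,.
\end{equation}
In particular $A^n_t\leq|v|+\sup_{[0,t]}|B|$. The pairs $(B^n,\d A^n)$ are thus tight, for the Skorohod topology on the first coordinate and the vague topology on the second.

By Skorohod's representation, we may suppose that they converge a.s. along a subsequence to $(B,\d A)$. Set $A_t=\d A([0,t])$. Then $X^n$ converges locally uniformly, and (\ref{R1}) holds in the limit. For $t<t'$ and $n$ large, the increments of $B^n$ after $t'$ are independent of $(B^n,A^n)$ on $[0,t]$. It follows that $B$ is a L\'evy process in the usual augmentation of the filtration generated by $(B,A)$.

The implication (\ref{closed}) passes to the limit when $s$ and $t$ are continuity points of $(B,A)$. With $s=0$ and $t\to0+$, it shows that $A_0>0$ would entail $x=0$ and $v<0$. Hence $A_0=0$. If $\tau>0$ belongs to the support of $\d A$, we let $s\uparrow\tau$ and $t\downarrow\tau$, and get
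$$X_\tau=0\quad\hbox{and}\quad 0\leq V_\tau\leq(\Delta B_\tau)^+\,.$$
So (\ref{R2}) can fail only if $\Delta A_\tau>0$ and $\Delta B_\tau>0$ at some time $\tau$. In that case $X_\tau=0$ and $V_{\tau-}\leq-\Delta A_\tau<0$. But the set $\{t: X_t=0,V_{t-}<0\}$ is predictable and countable. By the compensation formula, it contains no jump time of $B$, a.s. \QED

\vskip 2mm
The proof of uniqueness requires one more observation, concerning the continuous part $A^c$ of $A$.

\begin{lemma}\label{L5}
If $\Phi'$ is bounded on $]0,\infty[$, then $A^c\equiv0$ for every reflecting solution.
\end{lemma}

\proof By Corollary \ref{C1}, the integral $\int_0^\infty a\e^{-av}\E_{0,v}(1-\e^{-q\zeta})\d v$ stays away from $0$ as $a\to\infty$. For a given path of $B$, the return time from $(0,v)$ decreases as $v\downarrow0$, and its limit is thus positive with positive probability. On this event, $\int_0^tB_s\d s\geq0$ for all small enough $t$. By Blumenthal's $0$-$1$ law, the latter holds a.s.

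Let $T=\inf\{t: A^c_t>0\}$ and work on $\{T<\infty\}$. The measure $\d A$ charges $]T,T+\varepsilon[$ for every $\varepsilon>0$, so $X_T=V_T=0$ by right-continuity. The strong Markov property of $B$ now gives
$$X_{T+t}\geq\int_0^t(A_{T+s}-A_T)\,\d s>0$$
for all small enough $t>0$. This contradicts (\ref{R2}), and hence $T=\infty$ a.s. \QED

\begin{theorem}\label{T2}
For every L\'evy process $B$ and every initial state, there is a reflecting solution $(X,V,A)$. Its law is unique, and $(X,V)$ has the strong Markov property. When the initial state is $(0,0)$, we have for all $q,a>0$ and $z=\xi+ik\in\H_-$
\begin{equation}\label{resolvent}
\E\Big(\int_0^\infty\e^{-qt-aA_t}\,\e^{ikV_t}\J(\xi X_t)\,\d t\Big)=\frac{\Phi'(z)}{\Phi'(a)}\,.
\end{equation}
\end{theorem}

\proof Consider any reflecting solution started from $(0,0)$, and set
$$M(\cdot)=\E\Big(\int_0^\infty\e^{-qt-aA_t}{\bf 1}_{\{(X_t,V_t)\in\cdot\}}\d t\Big)\,.$$
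We apply It\^o's formula to $\e^{-qt-aA_t}u(X_t,V_t)$, where $u$ is a test function. Each jump of $V$ is split into the jump of $B$, which is accounted for by $\G$, followed by that of $A$. By (\ref{R2}), the latter takes the particle from $(0,-\Delta A_t)$ to $(0,0)$. The terms which come from $A$ therefore add up to
$$\int_0^\infty\e^{-qt-aA_t}\big(\hat\varphi'(0)-a\hat\varphi(0)\big)\d A^c_t+\sum_{t>0}\e^{-qt-aA_{t-}}\big(\e^{-a\Delta A_t}\hat\varphi(0)-\hat\varphi(-\Delta A_t)\big)\,.$$
They converge absolutely and are bounded, because
\begin{equation}\label{bound}
a\int_0^\infty\e^{-aA_t}\d A^c_t+\sum_{t>0}\e^{-aA_{t-}}(1-\e^{-a\Delta A_t})\leq1\,.
\end{equation}
Thus the local martingale in It\^o's formula is bounded as well. Taking expectations, we find that $M$ fulfills (\ref{balance}) with
$$G(b)=1+\E\Big((b-a)\int_0^\infty\e^{-qt-aA_t}\d A^c_t+\sum_{t>0}\e^{-qt-aA_{t-}}\big(\e^{-a\Delta A_t}-\e^{-b\Delta A_t}\big)\Big)\,.$$
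For $b\in\overline\H_+$ and $y\geq0$, we have $|\e^{-ay}-\e^{-by}|\leq\min(2,|b-a|y)$. By (\ref{bound}) and dominated convergence, $G$ is continuous on $\overline\H_+$ and holomorphic on $\H_+$, with $|G(b)|\leq c(1+|b|)$. Moreover $G(a)=1$ and
\begin{equation}\label{slope}
\lim_{b\to+\infty}\frac{G(b)}b=\E\Big(\int_0^\infty\e^{-qt-aA_t}\d A^c_t\Big)\,.
\end{equation}

Lemma \ref{Lemma2} and Proposition \ref{P1} now provide a polynomial $P$ such that
$$G=(P\circ\Phi)\,\Phi'\ \hbox{ on }\H_+\,,\qquad\widetilde M=(P\circ\Phi)\,\Phi'\ \hbox{ on }\H_-\,.$$
Suppose that $P$ is not constant. By convexity, $\Phi(b)\geq b$ and $\Phi'(b)\geq1$ for $b\geq1$. Hence $|G(b)|\geq c\,b\,\Phi'(b)$ for large $b$. It follows that $\Phi'$ is bounded and that the limit (\ref{slope}) is positive, which contradicts Lemma \ref{L5}. So $P$ is constant, and equal to $1/\Phi'(a)$ since $G(a)=1$. This proves (\ref{resolvent}).

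By inversion of the transforms and right-continuity, (\ref{resolvent}) determines the law $\mu_t$ of $(X_t,V_t,A_t)$ for every $t$. Now take any solution and any finite stopping time $S$. The shifted triple
$$(X_{S+t},V_{S+t},A_{S+t}-A_S)\,,\qquad t\geq0\,,$$
still solves (\ref{R1}) and (\ref{R2}) after conditioning on an event of ${\cal F}_S$. On $\{X_S=V_S=0\}$, its conditional law at time $t$ given ${\cal F}_S$ is thus $\mu_t$. On the complementary event, the particle performs a free Langevin motion until its next impact. At that time, (\ref{R2}) forces $A$ to jump by $-\dot Y_\zeta$ and the new state to be $(0,0)$, so we are back to the preceding case. Altogether, the conditional law of the shifted triple at time $t$ is a function of $(X_S,V_S)$ which is the same for all $S$ and all solutions. This yields the strong Markov property and determines the finite-dimensional distributions. Existence is given by Lemma \ref{L4}. \QED

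\vskip 2mm
In particular, the whole sequence $X^n$ in the proof of Lemma \ref{L4} converges in law to $X$. We also obtain the factorization announced in the Introduction.

\begin{corollary}\label{C2}
Start the particle from $(0,0)$, and let $\ee$ be an independent exponential time with parameter $q$. Then $A_\ee$ and $(X_\ee,V_\ee)$ are independent, (\ref{intro2}) holds, and
$$\E\big(\e^{ikV_\ee}\J(\xi X_\ee)\big)=q\,\frac{\Phi'(z)}{\Phi'(0)}\,,\qquad z\in\H_-\,.$$
\end{corollary}

\proof The last formula follows by letting $a\to0+$ in (\ref{resolvent}). Substituting it back into (\ref{resolvent}) gives the independence and the Laplace transform of $A_\ee$. Finally, $B_\ee=V_\ee-A_\ee$. \QED

\section{Explicit formulas and scaling exponents}

Suppose first that $B$ has no positive jumps and is not non-increasing. Its Laplace exponent $\psi(b)=\ln\E(\e^{bB_1})$ extends to $\overline\H_+$, where it is $O(1+|b|^2)$, and $\psi(ik)=-\Psi(k)$. The function $q-\psi$ has a single zero $b_0$ in $\overline\H_+$, which is real, positive and simple; this can be read on the Wiener-Hopf factorization, see Theorem VII.4 in \cite{Be96}. Set
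$$N(b)=\int_{b_0}^b(\psi(y)-q)\,\d y\,.$$

\begin{proposition}\label{P2}
Under these assumptions,
$$\frac{\Phi(b)}{\Phi(b_0)}=1+{\rm sgn}(b-b_0)\sqrt{\frac{N(b)}{N(0)}}\,,\qquad b\geq0\,.$$
The reflecting process started from $(0,0)$ satisfies
$$\E\big(\e^{ikV_\ee}\J(\xi X_\ee)\big)=\Big(1-\frac{Q(z)}{N(0)}\Big)^{-1/2}\quad\hbox{and}\quad\P(X_\ee>x)=\exp\Big(-2\sqrt{N(0)x}\Big)\,.$$
\end{proposition}

\proof The function $f$ which equals $Q$ on $\overline\H_-$ and $N(0)-N$ on $\overline\H_+$ is $\Psi$-analytic with polynomial growth. So $f=P\circ\Phi$ for some polynomial $P$. On $\H_-$, we have $(P'\circ\Phi)\Phi'=1$, and $\Phi'$ is bounded by Corollary \ref{C2}. Hence $P'\circ\Phi$ has no zero in $\overline\H_-$. On $\H_+$, we have $(P'\circ\Phi)\Phi'=q-\psi$. Thus $P'$ has exactly one zero, which is simple and located at $\Phi(b_0)$. Since $f(0)=0$ and $f(b_0)=N(0)$, this means that
$$1-f/N(0)=(1-\Phi/\Phi(b_0))^2\,.$$
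The first formula follows, and the second is then given by Corollary \ref{C2}. For the third, take $k=0$ and recall that $\int_0^\infty\e^{-s}J_0(\lambda s)\d s=(1+\lambda^2)^{-1/2}$. This identifies the law of $X_\ee$ with that of $E^2/(4N(0))$, where $E$ is a standard exponential variable. \QED

\vskip 2mm
For instance, when $B$ is a Wiener process, $b_0=\sqrt{2q}$ and $N(0)=b_0^3/3$, and $\Phi'(b)$ is proportional to $(b+b_0)/\sqrt{b+2b_0}$.

We turn to the case when $B$ is strictly stable, with index $\alpha\in]0,2]$ and positivity parameter $\rho=\P(B_1>0)\in]0,1[$. We normalize it so that $\Psi(k)=k^\alpha\e^{-i\pi\alpha(\rho-1/2)}$ for $k>0$. The exponent
$$\theta=\frac{1-\rho}{1+\alpha\rho}$$
found by Profeta and Simon \cite{PS} arises here from the welding of two sectors. For the Wiener process, we recover the value $1/4$ of \cite{Gol} and \cite{Be07}.

\begin{proposition}\label{P3}
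In the stable case, $\P_{0,1}(\zeta>t)\sim c\,t^{-\theta}$ as $t\to\infty$. For the reflecting process started from $(0,0)$, the closure of $\{t: X_t=V_t=0\}$ is the closed range of a stable subordinator with index $\theta$. In particular its Hausdorff dimension is $\theta$ a.s.
\end{proposition}

\proof Set $\beta=\pi/2-\pi\alpha(\rho-1/2)\in]0,\pi[$ and $\sigma=1+\alpha\theta$. Define $Q_0$ and $\Omega_0$ as $Q$ and $\Omega$, but with $q=0$. Then $Q_0(ik)=\e^{i\beta}k^{1+\alpha}/(1+\alpha)$ for $k>0$, and $\Omega_0$ is the sector $\{\beta<\arg w<2\pi-\beta\}$. One checks that $\sigma/2+(1-\beta/\pi)\sigma/(1+\alpha)=1$. Therefore the maps
$$b\mapsto b^\sigma\ \hbox{ on }\H_+\,,\qquad\chi_0(w)=-\big(-(1+\alpha)w\big)^{\sigma/(1+\alpha)}\ \hbox{ on }\Omega_0$$
have complementary sectors as images, and $\chi_0(Q_0(ik))=(ik)^\sigma$.

To compare this welding with that for $q>0$, consider on $\overline\Omega_0$
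$$T(w)=w+iq\big((1+\alpha)|w|\big)^{1/(1+\alpha)}\,\frac{\pi-\arg w}{\pi-\beta}\,.$$
It maps $Q_0(ik)$ to $Q(ik)$, and its differential is ${\rm Id}+O(|w|^{-\alpha/(1+\alpha)})$. It is thus a diffeomorphism between neighborhoods of infinity in $\overline\Omega_0$ and $\overline\Omega$. The map $h$ given by $h(b^\sigma)=\Phi(b)$ and $h(\chi_0(w))=\Phi\circ Q^{-1}\circ T(w)$ is then quasiconformal near infinity, with Beltrami coefficient $\mu(\omega)=O(|\omega|^{-\alpha/\sigma})$. Since $|\mu(\omega)|/|\omega|^2$ is integrable near infinity, the Teichm\"uller-Wittich-Belinskii theorem (\cite{LV}, Section V.6) shows that $h(\omega)/\omega$ has a finite nonzero limit. That is,
\begin{equation}\label{power}
\Phi(b)\sim c\,b^{1+\alpha\theta}\,,\qquad b\to+\infty\,.
\end{equation}

Take $q=1$. By Corollary \ref{C1}, Karamata's Tauberian theorem and monotonicity in $v$, we get $\E_{0,v}(1-\e^{-\zeta})\sim c\,v^{\alpha\theta}$ as $v\to0+$. By scaling, the left-hand side equals $\E_{0,1}(1-\exp(-v^\alpha\zeta))$. A second application of the Tauberian theorem gives the first assertion.

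By uniqueness in Theorem \ref{T2}, the reflecting process inherits the scaling property of $B$. The state $(0,0)$ is not absorbing, since $B$ is not monotone. Nor is it left forever at once, since $A\not\equiv0$ by (\ref{intro2}) and (\ref{power}). By scaling, it is then regular and instantaneous, and the inverse $\ell^{-1}$ of its local time is a stable subordinator with some index $\gamma\in]0,1[$. The pair $(\ell^{-1},A\circ\ell^{-1})$ is a bivariate subordinator, whose Laplace exponent satisfies $\kappa(\lambda^\alpha q,\lambda a)=\lambda^{\alpha\gamma}\kappa(q,a)$. As $A$ is constant on excursion intervals, the compensation formula gives $\E(\e^{-aA_\ee})=\kappa(q,0)/\kappa(q,a)$. By (\ref{intro2}), $\Phi'(a)$ is thus proportional to $\kappa(1,a)$, which is equivalent to $\kappa(0,1)a^{\alpha\gamma}$ as $a\to\infty$. Comparing with (\ref{power}), we conclude that $\gamma=\theta$. \QED

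\section{Time spent above the origin}

In this last section, the obstacle is removed, $B$ is a Wiener process and $Y$ starts from $(0,0)$. We are interested in the law of
$$\Gamma=\int_0^1{\bf 1}_{\{Y_t>0\}}\,\d t\,.$$
Its first five moments are given in \cite{Bou,Bur}. There is now one welding on each side of the origin, and the two combine into a single Riemann map.

For $q_+,q_->0$, consider the domain between two branches of hyperbolas
$$D=\Big\{\xi+ik: -\sqrt{2q_++k^2/3}<\xi<\sqrt{2q_-+k^2/3}\Big\}\,.$$
Let $\Theta$ be the conformal map from $D^+=D\cap\{k>0\}$ onto the upper half-plane with $\Theta(0)=0$, $\Theta'(0)=1$ and $\Theta(\infty)=\infty$. The map $b\mapsto b^{-3}$ sends the remote part of $D^+$ onto one side of an arc of class ${\cal C}^{1,2/3}$ through $0$. By Kellogg's theorem (\cite{Po}, Section 3.3), we have $|\Theta(b)|\sim c|b|^3$ at infinity.

\begin{theorem}\label{T3}
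For all $q_+,q_->0$,
$$\E\Big(\frac1{q_+\Gamma+q_-(1-\Gamma)}\Big)=\frac p{q_+}+\frac{1-p}{q_-}\,,\quad\hbox{where}\quad p=\frac1\pi\int_0^\infty\frac{\d k}{\Theta\big(\sqrt{2q_-+k^2/3}+ik\big)}\,.$$
\end{theorem}

\proof Kill $Y$ at rate $q_+$ when it is positive and at rate $q_-$ when it is negative. Let $M_+$ be the potential measure of the killed process $(Y,\dot Y)$, restricted to $\{x>0\}$, and $M_-$ that of $(-Y,-\dot Y)$. Denote by $p=q_+M_+(\R_+\times\R)$ the probability that $Y$ is killed while positive. The mean lifetime is $p/q_++(1-p)/q_-$. By scaling, it is also the expectation in the statement. It remains to compute $p$.

Set $G_\pm(ik)=(q_\pm+k^2/2)\widetilde M_\pm(ik)$. Dynkin's formula for $\hat\varphi(v)$ gives
\begin{equation}\label{sum}
G_+(ik)+G_-(-ik)=1\,.
\end{equation}
As $Y$ is of class ${\cal C}^1$ and spends zero time at $0$, Dynkin's formula also applies to the Lipschitz function $(\J(\xi x^+)-1)\hat\varphi(v)$. It shows that $(M_+,G_+)$ fulfills (\ref{balance}) with $q=q_+$. By symmetry, so does $(M_-,G_-)$ with $q=q_-$.

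Here $\Omega=\H_-$, and on the imaginary axis $Q$ coincides with the polynomial $C_\pm(b)=q_\pm b-b^3/6$. Lemma \ref{Lemma2} thus provides two functions $F_\pm$, holomorphic on $\H_-$ and continuous on $\overline\H_-$, such that
$$F_\pm(C_\pm(ik))=\int_0^{ik}G_\pm(b)\,\d b\,.$$
Their derivatives are bounded. On the negative axis, $F_\pm$ is real and $F'_\pm(\xi)=\widetilde M_\pm(\xi)$ tends to $0$ as $\xi\to-\infty$. An elementary calculation shows that $C_\pm$ maps the region $\{-\sqrt{2q_\pm+k^2/3}<\xi<0\}$ into $\H_-$, and its left boundary into the negative axis. We may therefore define on $\overline D$
$$h(b)=F_+(C_+(b))\ \hbox{ if }\Re b\leq0\,,\qquad h(b)=b+F_-(C_-(-b))\ \hbox{ if }\Re b\geq0\,.$$
The two expressions agree on the imaginary axis by (\ref{sum}). So $h$ is holomorphic on $D$, with $h(0)=0$, $h'(0)=G_+(0)=p$ and $|h(b)|\leq c(1+|b|^3)$. It is real on the real segment. On the left branch, it is real and $o(|b|^3)$. On the right branch, $\Im h(b)=\Im b$.

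Transport $h$ to the upper half-plane by setting $H=h\circ\Theta^{-1}$. Then $|H(\omega)|\leq c(1+|\omega|)$. The boundary values of $\Im H$ vanish to the left of $s_0=\Theta(\sqrt{2q_-})>0$, and equal $k(s)=\Im\Theta^{-1}(s)=O(s^{1/3})$ for $s\geq s_0$. The difference between $\Im H$ and the Poisson integral of these values is harmonic, vanishes on $\R$ and grows at most linearly. It is thus a multiple of $\Im\omega$, and since $H(0)=0$, there is a real number $\lambda$ such that
$$H(\omega)=\lambda\omega+\frac1\pi\int_{s_0}^\infty k(s)\Big(\frac1{s-\omega}-\frac1s\Big)\d s\,.$$
As $\omega\to-\infty$, both $H(\omega)$ and the integral are $o(|\omega|)$, so $\lambda=0$. We conclude that $p=H'(0)=\pi^{-1}\int_{s_0}^\infty k(s)s^{-2}\d s$, and an integration by parts yields the stated formula. \QED

\vskip 2mm
Theorem \ref{T3} gives the Stieltjes transform of $\Gamma$, and hence characterizes its law. As a check, when $q_+=q_-=q$ we have $\Theta(b)=b-b^3/(6q)$, and the integral gives $p=1/2$, as symmetry requires.

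\end{document}
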